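\documentclass[reqno,12pt]{article}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\def\C{\mathbb C}\def\R{\mathbb R}\def\D{\mathbb D}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\fr{\mathfrak r}\def\fs{\mathfrak s}\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cT{\mathcal T}\def\bH{\mathbf H}
\def\Hom{\mathrm{Hom}}\def\Sol{\mathrm{Sol}}\def\Ind{\mathrm{Ind}}
\def\ori{\mathrm{or}}\def\codim{\mathrm{codim}\,}\def\Re{\mathrm{Re}\,}

\title{Multiplicities of distinguished representations for reductive symmetric spaces}
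\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G/H$ be a reductive symmetric space of arbitrary rank. We compute the multiplicity in $C^\infty(G/H)$ of every standard module with regular infinitesimal character. It is the number of positions of the Langlands parameter that are adapted to $H$. This gives the exact multiplicities of the tempered representations with regular infinitesimal character, and a necessary condition for an irreducible representation with regular infinitesimal character to occur. For a unitary representation with the infinitesimal character of a finite dimensional representation, we prove that the $H$-invariant functionals correspond bijectively to the $K\cap H$-invariant functionals on the lowest $K$-types. If $G$ is connected, such a representation occurs at most once.
\end{abstract}

\section*{Introduction}

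For reductive symmetric spaces $G/H$ of split rank one, van den Ban, Kuit and Schlichtkrull \cite{BKS} showed that a $K$-spherical discrete series representation occurs only once in $L^2(G/H)$. Their theorem belongs to a larger problem, which is the subject of Bien's book \cite{Bien}: decide which representations of $G$ can be realized in functions on $G/H$, and in how many ways. We study this problem in $C^\infty(G/H)$, without any condition on the rank.

Let $K$ be a maximal compact subgroup of $G$ that is stable under the involution $\sigma$ defining $H$, and put $K_H=K\cap H$. For a Harish-Chandra module $V$ with smooth globalization $V^\infty$ let
$$
m(V)=\dim\Hom_H(V^\infty,\C)=\dim\Hom_{\fg,K}\big(V,C^\infty(G/H)\big).
$$
One calls $V$ distinguished if $m(V)>0$. The number $m(V)$ is finite \cite{Ban87}, and it is bounded on irreducible modules \cite{KO}. It was computed in \cite{Ban88,CD} for generalized principal series with generic continuous parameter. Invariant functionals on cohomologically induced modules were constructed by Flensted-Jensen \cite{FJ} and by Sun \cite{Sun}. For particular pairs $(G,H)$, Bruhat theory has led to upper bounds or to exact values; see for instance \cite[Appendix B]{FLO} and \cite{ST}. In general that method leaves open which transversal derivatives contribute, and which functionals extend from an orbit to its closure. We know of no earlier formula that applies to all pairs and to non-generic parameters.

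The irreducible modules with regular infinitesimal character are classified by the $K$-conjugacy classes of parameters $\gamma=(T,\Gamma,\Lambda)$. Here $T$ is a $\theta$-stable Cartan subgroup, $\Gamma$ is a character of $T\cap K$ and $\Lambda\in\ft_\C^*$ is regular; see Section \ref{s:not}. We write $I(\gamma)$ for the standard module and $J(\gamma)$ for its irreducible quotient. Let $\fq$ be the $-1$ eigenspace of $\sigma$ in $\fg$. We say that $\gamma$ is \emph{adapted} to $H$ if the following holds.
\begin{enumerate}[(a)]
\item $\fb=\ft\cap\fq$ is a Cartan subspace of $\fq$. Let $\fl$ be its centralizer in $\fg$.
\item $\Lambda|_{\ft\cap\fh}$ is half the sum of the roots of $\ft$ in a Borel subalgebra of $\fl_\C$ that lies in the complexification of a minimal parabolic subalgebra of $\fl$.
\item $\Gamma$ is trivial on $T\cap K_H$.
\end{enumerate}
Our main result is the following.

\begin{Thm}\label{t:standard}
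For every parameter $\gamma$, the multiplicity $m(I(\gamma))$ equals the number of $K_H$-conjugacy classes of adapted parameters in the $K$-conjugacy class of $\gamma$.
\end{Thm}

As an example take $G=\mathrm{GL}(n,\C)$ and $H=\mathrm U(p,q)$, and let $I(\gamma)$ be induced from characters $\chi_1,\dots,\chi_n$ of $\C^\times$. The theorem says that $m(I(\gamma))=0$ unless the set of the $\chi_i$ is stable under $\chi(z)\mapsto\chi(\bar z)$. If it is stable, with $n-2k$ fixed elements, then $m(I(\gamma))=\binom{n-2k}{p-k}$.

The next theorem concerns irreducible modules. In (iii), $H^d$ and $X_\R$ are the dual of $K$ and the flag manifold of the Riemannian form of $G/H$; they are defined in Section \ref{s:bv}.

\begin{Thm}\label{t:irr}
Let $J=J(\gamma)$ be irreducible with regular infinitesimal character.
\begin{enumerate}[(i)]
\item We have $m(J)\le m(I(\gamma))$, with equality if $J$ is tempered.
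\item If $J$ is distinguished, then $\gamma$ is $K$-conjugate to an adapted parameter. If moreover $H=G^\sigma$, then $J\circ\sigma$ is equivalent to the contragredient of $J$.
\item Suppose that all $H^d$-orbits in $X_\R$ have even codimension, and that $J$ has the infinitesimal character of a finite dimensional representation of $G_\C$. Then $m(J)=m(I(\gamma))$.
\end{enumerate}
\end{Thm}

Lapid and Prasad have conjectured the self-duality in (ii) at the level of $L$-packets; see \cite{Prasad}. The hypothesis on the orbits in (iii) holds, for instance, for $\mathrm{SL}(2n,\C)/\mathrm{Sp}(2n,\C)$ and for the complex hyperbolic spaces. For all pairs, Proposition \ref{p:formula} expresses $m(J)$ as the dimension of a local cohomology group.

The same analysis gives a complete answer for the unitary representations that have non-zero $(\fg,K)$-cohomology with finite dimensional coefficients.

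\begin{Thm}\label{t:unitary}
Let $V$ be an irreducible unitarizable Harish-Chandra module with the infinitesimal character of a finite dimensional representation of $G_\C$, and let $V_0$ be the sum of its lowest $K$-types. Then restriction is an isomorphism
$$
\Hom_H(V^\infty,\C)\longrightarrow\Hom_{K_H}(V_0,\C).
$$
If $G$ is connected, then $m(V)\le1$.
\end{Thm}

Thus $V$ is distinguished exactly when its lowest $K$-type is. The functionals constructed in \cite{FJ,Sun} were known to be non-zero on that $K$-type. The new assertion is that there are no other functionals, and no other distinguished modules in this class. Let $G$ be connected and semisimple. By \cite{OM,Vogan88} the theorem applies to every discrete series representation for $G/H$ with regular infinitesimal character, so every embedding of such a representation into $C^\infty(G/H)$ is square integrable.

We do not treat singular infinitesimal characters. There the last statement is false, by an example of Kr\"otz, Kuit and Schlichtkrull \cite{KKS}. In particular, our results do not contain those of \cite{BKS}, since a non-trivial $K$-spherical discrete series representation has singular infinitesimal character.

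The proofs combine known tools. Following Flensted-Jensen \cite{FJ} and Oshima and Matsuki \cite{OM}, we realize eigenfunctions on $G/H$ as hyperfunctions on a real flag manifold. The use of localization to study $m(V)$ goes back to Bien \cite{Bien}, and the use of solution sheaves to compute intertwining maps is due to Kashiwara and Schmid \cite{KaS}. Our point is that the solution complex of a standard module is a direct image from a single orbit. Its hyperfunction solutions can therefore be counted on that orbit, and no extension problem arises.

Section \ref{s:not} fixes notation. In Sections \ref{s:bv} and \ref{s:formula} we convert $m(V)$ into a topological invariant. Theorems \ref{t:standard}, \ref{t:irr} and \ref{t:unitary} are then proved in Sections \ref{s:proof}, \ref{s:irr} and \ref{s:unitary}.

\section{Notation and preliminaries}\label{s:not}

Let $G_\C$ be a connected reductive algebraic group defined over $\R$, and let $G$ be an open subgroup of its group of real points. Let $\sigma$ be an involution of $G_\C$ that is defined over $\R$ and preserves $G$, and let $H$ be an open subgroup of $G^\sigma$. We fix a Cartan involution $\theta$ commuting with $\sigma$, with fixed point group $K$, and write $\fg=\fh\oplus\fq=\fk\oplus\fp$ for the eigenspace decompositions. The group $K_H$ meets every component of $H$. We write $K_\C\subseteq G_\C$ for the complexification of $K$, and $c$ for the conjugation of $\fg_\C$ with respect to $\fk+i\fp$.

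A Cartan subspace is a maximal abelian subspace $\fb$ of $\fq$ consisting of semisimple elements. Its centralizer $L$ in $G$ satisfies
\begin{equation}\label{e:l}
\fl=\fb\oplus(\fl\cap\fh).
\end{equation}

A \emph{parameter} is a triple $\gamma=(T,\Gamma,\Lambda)$. Here $T=(T\cap K)A$ is a $\theta$-stable Cartan subgroup, and $\Lambda\in\ft_\C^*$ is regular and real on the imaginary coroots. The character $\Gamma$ of $T\cap K$ has differential $(\Lambda+\rho_n-\rho_c)|_{\ft\cap\fk}$, where $\rho_n$ and $\rho_c$ are the half sums of the non-compact and the compact imaginary roots that are positive on $\Lambda$. Let $MA$ be the centralizer of $A$. Let $\delta$ be the discrete series representation of $M$ with Harish-Chandra parameter $\Lambda|_{\ft\cap\fk}$ whose lowest $M\cap K$-type has highest weight $\Gamma$. Choose $N$ so that $\Re\Lambda|_\fa$ is dominant. Then
$$
I(\gamma)=\Ind_{MAN}^G(\delta\otimes\Lambda|_\fa)
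$$
has a unique irreducible quotient $J(\gamma)$. The map $\gamma\mapsto J(\gamma)$ is a bijection from $K$-conjugacy classes of parameters onto the irreducible modules with regular infinitesimal character \cite[Chapter 6]{Vogan81}.

Let $Y$ be the variety of Borel subalgebras of $\fg_\C$. If $y\in Y$ contains $\ft_\C$, we call a root positive at $y$ if it does not occur in $y$. A weight $\Lambda$ of the abstract Cartan subalgebra then specializes to a weight $\Lambda_y\in\ft_\C^*$. Let $\cD_\Lambda$ be the sheaf of twisted differential operators which acts on local sections of a line bundle with fibre weight $\Lambda-\rho$. We call $\Lambda$ \emph{dominant regular} if $\langle\Lambda,\alpha^\vee\rangle\notin\{0,-1,-2,\dots\}$ for all positive roots $\alpha$. In that case $V\mapsto\cD_\Lambda\otimes_{U(\fg)}V$ is an equivalence from Harish-Chandra modules with infinitesimal character $\Lambda$ to $K_\C$-equivariant coherent $\cD_\Lambda$-modules \cite{BB}. The latter are regular holonomic.

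Let $j:O\to Y$ be the affine embedding of a smooth, locally closed, $K_\C$-stable subvariety, with normal bundle $N_O$. Let $\tau$ be an equivariant line bundle on $O$ with a connection compatible with $\Lambda-\rho$. We write $j_!\tau$ for its direct image with proper support. Near $O$, the sections of $j_!\tau$ that are killed by the ideal of $O$ form the line bundle
$$
F=\tau\otimes\det N_O .
$$

We use the following standard facts; see \cite{HMSW,Vogan83,Milicic} and \cite{Matsuki}. Let $\Lambda$ be any dominant regular representative of the infinitesimal character of $I(\gamma)$. Let $y\supseteq\ft_\C$ be the point at which $\Lambda$ specializes to the third entry of $\gamma$, and put $O=K_\C\,y$. Then the localization of $I(\gamma)$ is $j_!\tau$, where $\tau$ has rank one and is determined by $F_y=\Gamma$. If $T'$ is another $\theta$-stable Cartan subgroup and $y'\supseteq\ft'_\C$, then $y'\in O$ if and only if $(T',y')$ is $K$-conjugate to $(T,y)$.

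\section{$H$-fixed vectors and boundary values}\label{s:bv}

Let $\fg^d$ be the real form of $\fg_\C$ fixed by $\sigma c$. It has Cartan decomposition $\fk^d\oplus\fp^d$, where
$$
\fk^d=\fg^d\cap\fh_\C,\qquad \fp^d=i(\fk\cap\fq)\oplus(\fp\cap\fq).
$$
The subalgebra $\fh^d=\fg^d\cap\fk_\C$ is a real form of $\fk_\C$. Let $G^d$, $K^d$ and $H^d$ be the subgroups of $G_\C$ generated by $K_H$ and by the corresponding analytic subgroups. Then $H^d\subseteq K_\C$, and $K_H$ is a maximal compact subgroup of $H^d$. Let $o$ be the origin of the Riemannian symmetric space $G^d/K^d$.

From now on $V$ is a Harish-Chandra module with a regular infinitesimal character.

\begin{Lemma}\label{l:dual}
The formula $\eta(v)=\phi(v)(o)$ defines an isomorphism $\phi\mapsto\eta$,
$$
\Hom_{\fg,K_H}\big(V,C^\infty(G^d/K^d)\big)\longrightarrow\Hom_H(V^\infty,\C).
$$
\end{Lemma}

\begin{proof}
By the automatic continuity theorem of van den Ban and Delorme \cite{BD}, the right-hand side is the space of $(\fh,K_H)$-invariant functionals on $V$. So the map is well defined.

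The functions $\phi(v)$ are eigenfunctions of the Laplacian, hence analytic. Their derivatives at $o$ are the numbers $\eta(uv)$ with $u\in U(\fg)$. Hence a $\fg$-homomorphism $\phi$ is determined by $\eta$.

Conversely, the matrix coefficients of a given $\eta$ are $K$-finite functions on $G/H$. Flensted-Jensen's duality \cite[Theorem 2.3]{FJ}, applied to the identity components, maps these to smooth functions on $G^d/K^d$. It commutes with $\fg_\C$ and preserves the value at the origin. This gives a $\fg$-homomorphism $\phi$ with the given $\eta$, and it commutes with $K_H$ by uniqueness.
\end{proof}

Let $X_\R$ be the manifold of minimal parabolic subalgebras of $\fg^d$. It is the set of real points of a partial flag variety $X$ of $\fg_\C$. Put $n=\dim_\C X$ and let $\varpi:Y\to X$ be the projection.

For $x\in X_\R$ the space $\fb_x=x\cap\fp^d$ is maximal abelian in $\fp^d$. We call a root of $\fb_x$ positive if it does not occur in $x$. The group $K^d$ identifies all these spaces with one abstract space $\fb^d$, which has a positive system and a Weyl group $W^d$. We view $\fb^{d*}_\C$ as a space of abstract weights. Let $\rho_0$ be the half sum of the positive roots of $\fg_\C$ that vanish on $\fb^d$, so that $\rho-\rho_0\in\fb^{d*}$.

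For $\lambda\in\fb^{d*}_\C$ let $\cL_\lambda$ be the $G^d$-homogeneous line bundle on $X_\R$ with fibre weight $\lambda+\rho_0-\rho$, on whose fibre at $x$ the stabilizer $K^d_x$ acts trivially. The Poisson transform of a hyperfunction section $f$ of $\cL_\lambda$ is the function $g\mapsto\langle g^{-1}f,1_\lambda\rangle$. Here $1_\lambda$ is a non-zero $K^d$-invariant density with values in the dual bundle. If $\Re\lambda$ is dominant, then by \cite{KKMOOT} this transform is an isomorphism
\begin{equation}\label{e:poisson}
\cB(X_\R,\cL_\lambda)\simeq\cE_\lambda
\end{equation}
onto a joint eigenspace of the algebra $\D\simeq S(\fb^d_\C)^{W^d}$ of invariant differential operators on $G^d/K^d$. Every joint eigenspace arises in this way. The infinitesimal character of $\cE_\lambda$ is $\lambda+\rho_0$.

Every element of $W^d$ is the restriction of an element of the Weyl group of $\fg_\C$ that fixes $\rho_0$. Consider the finitely many $W^d$-orbits of weights $\lambda$ for which $\lambda+\rho_0$ represents the infinitesimal character of $V$. We choose in each of them an element with dominant real part, and denote the resulting set by $\Xi$.

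\begin{Lemma}\label{l:dominant}
If $\lambda\in\Xi$, then $\lambda$ has trivial stabilizer in $W^d$, and $\Lambda=\lambda+\rho_0$ is dominant regular. Moreover,
$$
\Hom_{\fg,K_H}\big(V,C^\infty(G^d/K^d)\big)=\bigoplus_{\lambda\in\Xi}\Hom_{\fg,K_H}(V,\cE_\lambda).
$$
\end{Lemma}

\begin{proof}
An element of $W^d$ that fixes $\lambda$ has a lift that fixes the regular weight $\Lambda$. So it is trivial.

Suppose that $\beta$ is a positive root for which $\langle\Lambda,\beta^\vee\rangle$ is a negative integer. Since $\Re\langle\lambda,\beta^\vee\rangle\ge0$, we have $\langle\rho_0,\beta^\vee\rangle<0$. Hence $\langle\alpha,\beta^\vee\rangle<0$ for some simple root $\alpha$ that vanishes on $\fb^d$. Then $\beta^\vee+\alpha^\vee$ is a positive coroot, and $\langle\Lambda,\alpha^\vee\rangle=1$. Repeating the argument, we reach a coroot on which $\Lambda$ vanishes. This contradicts regularity.

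Let $\mathcal I\subseteq\D$ be the ideal generated by the image of the annihilator of $V$ in the centre of $U(\fg)$. The quotient map from a Cartan subalgebra to its set of Weyl group orbits is \'etale at regular points. Therefore $S(\fb^d_\C)/\mathcal IS(\fb^d_\C)$ is reduced. This algebra contains $\D/\mathcal I$, because $\D$ is a direct summand of $S(\fb^d_\C)$ as a $\D$-module. So $\D/\mathcal I$ is a product of copies of $\C$, indexed by $\Xi$. The last assertion follows.
\end{proof}

\section{A formula for $m(V)$}\label{s:formula}

Fix $\lambda\in\Xi$ and put $\Lambda=\lambda+\rho_0$. The bundle $\cL_\lambda$ extends to a holomorphic line bundle with a $\fg_\C$-action on a neighbourhood of $X_\R$ in $X$. Its pull-back $\cL$ is defined near the compact manifold
$$
S=\varpi^{-1}(X_\R)\subseteq Y,
$$
and the analytification of $\cD_\Lambda$ is there the sheaf of differential operators on $\cL$. For a coherent $\cD_\Lambda$-module $\cM$ we put $\Sol(\cM)=R\cH om_{\cD_\Lambda^{\rm an}}(\cM^{\rm an},\cL)$. Let $\ori$ be the pull-back to $S$ of the orientation sheaf of $X_\R$. For a complex of sheaves $\cF$ defined near $S$ we put
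$$
\bH^k(\cF)=H^k\big(S,\,R\Gamma_S(\cF)\otimes\ori\big).
$$

\begin{Prop}\label{p:formula}
Let $\cM_\lambda$ be the localization of $V$ at $\lambda+\rho_0$. Then
$$
\Hom_H(V^\infty,\C)\simeq\bigoplus_{\lambda\in\Xi}\bH^n\big(\Sol(\cM_\lambda)\big)^{K_H}.
$$
\end{Prop}

\begin{proof}
Locally $S\subseteq Y$ looks like $\R^n\times\C^l\subseteq\C^{n+l}$. Therefore $R\Gamma_S(\cL)\otimes\ori$ is concentrated in degree $n$. Its cohomology sheaf $\cB_S$ consists of the hyperfunction sections that are holomorphic along the fibres of $\varpi$; see \cite[Chapter I]{SKK}. Since $R\varpi_*\mathcal O_Y=\mathcal O_X$, we have $\Gamma(S,\cB_S)=\cB(X_\R,\cL_\lambda)$. As $\cM_\lambda=\cD_\Lambda\otimes_{U(\fg)}V$, we obtain
$$
\Hom_\fg\big(V,\cB(X_\R,\cL_\lambda)\big)=\Hom_{\cD_\Lambda^{\rm an}}(\cM_\lambda^{\rm an},\cB_S)=\bH^n\big(\Sol(\cM_\lambda)\big).
$$
The second equality holds because $R\Gamma_S$ commutes with $R\cH om(\cM_\lambda^{\rm an},\,\cdot\,)$. These identifications are $K_H$-equivariant. Now apply Lemma \ref{l:dual}, Lemma \ref{l:dominant} and (\ref{e:poisson}).
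\end{proof}

We evaluate this formula for $\cM_\lambda=j_!\tau$, with $\tau$ of rank one, in two cases. Either $O$ is a $K_\C$-orbit, or $O$ is the preimage of a smooth, closed, irreducible, $K_\C$-stable subvariety of $X$ that is stable under $\sigma c$. Put $Q=\varpi(O)$ and $Q_\R=Q\cap X_\R$.

In both cases $O\to Q$ is a submersion, and every component of $Q$ that meets $X_\R$ is stable under $\sigma c$. Hence $Q_\R$ is empty or a totally real submanifold of $Q$ of real dimension $\dim_\C Q$. It follows that $S\cap O$ is a closed submanifold of $O$ of real codimension $\dim_\C Q$. Let $\ori_N$ be the pull-back to $S\cap O$ of the orientation sheaf of the normal bundle $N_\R$ of $Q_\R$ in $X_\R$. For a local system $\cT$ on $O$, defined near $S$, the Thom isomorphism gives
\begin{equation}\label{e:thom}
\bH^k(Rj_*\cT)=H^{k-\dim Q}(S\cap O,\,\cT\otimes\ori_N).
\end{equation}
We also note that
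\begin{equation}\label{e:dim}
\codim O+\dim Q-n=\dim\varpi^{-1}(Q)-\dim O\ \ge\ 0 .
\end{equation}

\begin{Lemma}\label{l:orbit}
The space $\bH^n(\Sol(j_!\tau))$ is zero unless $O$ is open in $\varpi^{-1}(Q)$. If $O$ is open in $\varpi^{-1}(Q)$, then
$$
\bH^n\big(\Sol(j_!\tau)\big)^{K_H}=H^0(S\cap O,\cK)^{H^d},
$$
where $\cK$ is an $H^d$-equivariant local system of rank one. The stabilizer in $K_H$ of a point $y\in S\cap O$ acts on $\cK_y$ by the inverse of its character on $F_y$.
\end{Lemma}

\begin{proof}
The module $j_!\tau$ is regular holonomic. By the Riemann--Hilbert correspondence \cite[Theorem 7.1.1]{HTT},
$$
\Sol(j_!\tau)=Rj_*\cT[-\codim O],
$$
where $\cT$ is the local system of flat homomorphisms $\tau\to\cL|_O$. By (\ref{e:thom}) the group $\bH^n$ is the cohomology of $\cK=\cT\otimes\ori_N$ in degree $n-\codim O-\dim Q$. By (\ref{e:dim}) this degree is negative unless $O$ is open in $\varpi^{-1}(Q)$, and then it is zero.

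The group $H^d$ acts on $\tau$, $\cL$ and $N_\R$, hence on $\cK$. Its identity component fixes all sections of a local system, and $K_H$ meets each of its components. So invariance under $K_H$ and under $H^d$ are the same.

The stabilizer of $y$ in $K_H$ acts trivially on $\cL_y$. It is compact, and the fibre of $N_O$ at $y$ is the complexification of the fibre of $N_\R$. So it acts on $\ori_N$ and on $\det N_O$ by the same sign character. Hence it acts on $\cK_y$ as on $(\tau\otimes\det N_O)_y^{-1}=F_y^{-1}$.
\end{proof}

Concretely, a section of $\cK$ is a bundle map $F\to\cL\otimes|\det N_\R|$ over $S\cap O$, and sections of the latter bundle are $\cL$-valued delta functions along $S\cap O$. The corresponding homomorphism $j_!\tau\to\cB_S$ restricts on $F$ to this bundle map.

\section{Proof of Theorem \ref{t:standard}}\label{s:proof}

We first attach a Cartan subgroup to each $H^d$-orbit $Z\subseteq X_\R$. By Matsuki's theorem \cite[Theorem 1]{Matsuki}, $Z$ contains a point $x$ for which $\fb_x$ is $\theta$-stable, and $x$ is unique up to $K_H$. Then $\fb_x=i(\fb\cap\fk)\oplus(\fb\cap\fp)$ for a $\theta$-stable Cartan subspace $\fb$ of $\fq$. Thus the orbits $Z$ correspond to the $K_H$-conjugacy classes of such subspaces $\fb$ equipped with a positive system of roots.

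Let $L$ be the centralizer of $\fb$. The fibre $\varpi^{-1}(x)$ is the flag variety of $\fl_\C$. The stabilizer of $x$ in $K_\C$ acts on it through $(K\cap L)_\C$, which has a unique open orbit $U_x$.

Let $C_x\subseteq\varpi^{-1}(x)$ be the set of Borel subalgebras of $\fl_\C$ that lie in the complexification of a minimal parabolic subalgebra of $\fl$. This set is connected and is one orbit of the identity component of $K\cap L$. It is contained in $U_x$. If $M_L$ is the compact factor of a minimal Levi subgroup of $L$, then $U_x$ fibres over $(K\cap L)_\C/(M_L)_\C$ with compact fibres, and $C_x$ is the part lying over $(K\cap L)/M_L$. Hence $C_x$ is a deformation retract of $U_x$. By (\ref{e:l}), $C_x$ is also a single orbit of $K_H\cap L$.

Choose $y_Z\in C_x$. It contains a unique $\theta$-stable Cartan subalgebra $\ft_Z$ of $\fl$. We have $\ft_Z\cap\fq=\fb$, and the stabilizer of $y_Z$ in $K_H$ is $T_Z\cap K_H$. The pair $(T_Z,y_Z)$ is determined by $Z$ up to $K_H$.

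\begin{Prop}\label{p:count}
Let $\lambda\in\Xi$, and let $j_!\tau$ be the localization of $I(\gamma)$ at $\lambda+\rho_0$, where $\tau$ lives on the orbit $O$. Then the dimension of $\bH^n(\Sol(j_!\tau))^{K_H}$ is the number of $H^d$-orbits $Z\subseteq X_\R$ such that $y_Z\in O$ and $T_Z\cap K_H$ acts trivially on $F_{y_Z}$.
\end{Prop}

\begin{proof}
The condition $y_Z\in O$ says that $Z\subseteq Q_\R$ and that $O$ is open in $\varpi^{-1}(Q)$. By Lemma \ref{l:orbit}, both numbers are therefore zero unless $O$ is open in $\varpi^{-1}(Q)$. We assume that it is.

Since $\fh^d$ is a real form of $\fk_\C$, each $H^d$-orbit in $Q_\R$ is open, and hence also closed. So $H^0(S\cap O,\cK)^{H^d}$ is the direct sum, over the orbits $Z\subseteq Q_\R$, of the spaces
$$
H^0\big(\varpi^{-1}(Z)\cap O,\cK\big)^{H^d}=H^0(U_x,\cK)^{H^d_x}.
$$
As $\fb_x$ is $\theta$-stable, $H^d_x$ is the product of $K_H\cap L$ and a connected solvable group. Using the retraction onto $C_x$ we find that this space equals
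$$
H^0(C_x,\cK)^{K_H\cap L}=(\cK_{y_Z})^{T_Z\cap K_H}.
$$
By Lemma \ref{l:orbit} it has dimension one if $T_Z\cap K_H$ acts trivially on $F_{y_Z}$, and it is zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:standard}]
To a pair $(\lambda,Z)$, with $\lambda\in\Xi$ and $Z$ an $H^d$-orbit in $X_\R$, we assign the $K_H$-conjugacy class of $\big(T_Z,(\lambda+\rho_0)_{y_Z}\big)$. This pair satisfies (a) and (b). We claim that the assignment is a bijection onto the $K_H$-conjugacy classes of pairs $(T',\Lambda')$ that satisfy (a) and (b) and for which $\Lambda'$ represents the infinitesimal character of $I(\gamma)$.

Indeed, let $(T',\Lambda')$ be such a pair and put $\fb=\ft'\cap\fq$. The Weyl group orbit of $\Lambda'|_\fb$ determines one element $\lambda\in\Xi$. By Lemma \ref{l:dominant} there is exactly one positive system for $\fb$ at which $\lambda$ specializes to $\Lambda'|_\fb$. This positive system determines a point $x\in X_\R$, and hence an orbit $Z$. Finally, (b) determines the unique point of $C_x$ that contains $\ft'$ and at which $\lambda+\rho_0$ specializes to $\Lambda'$. This construction is inverse to the assignment, which proves the claim.

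Let $(\lambda,Z)$ correspond to $(T',\Lambda')$, and let $O$ and $F$ be attached to $\gamma=(T,\Gamma,\Lambda)$ at $\lambda+\rho_0$. By the facts recalled in Section \ref{s:not}, $y_Z\in O$ if and only if $(T',\Lambda')$ is $K$-conjugate to $(T,\Lambda)$. The stabilizer of $(T,\Lambda)$ in $K$ is the abelian group $T\cap K$. So in this case there is exactly one conjugate of $\gamma$ of the form $(T',\Gamma',\Lambda')$, and $\Gamma'$ is the character on $F_{y_Z}$. The last condition in Proposition \ref{p:count} is therefore condition (c) for this conjugate. The theorem now follows from Propositions \ref{p:formula} and \ref{p:count}.
\end{proof}

\section{Multiplicity of irreducible representations}\label{s:irr}

\begin{proof}[Proof of Theorem \ref{t:irr}]
The inequality in (i) holds because $J$ is a quotient of $I(\gamma)$. If $J$ is tempered, then $I(\gamma)=J$, since the infinitesimal character is regular. The first assertion of (ii) follows from (i) and Theorem \ref{t:standard}.

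For the second assertion we may assume that $\gamma$ is adapted. Let $L_1$ be the analytic subgroup with Lie algebra $[\fl,\fl]$. It is normal in $L$, and by (\ref{e:l}) it is contained in $H$. The Borel subalgebra in (b) and its opposite are conjugate by an element $w\in K\cap L_1$ that normalizes $T$. By (b) we have $w\Lambda=-\Lambda\circ\sigma$. For $t\in T\cap K$, both $wtw^{-1}t^{-1}$ and $t\sigma(t)$ lie in $T\cap K_H$; for the second element we use that $H=G^\sigma$. Hence (c) gives $w\Gamma=\Gamma=\Gamma^{-1}\circ\sigma$. Thus $w\gamma=(T,\Gamma^{-1}\circ\sigma,-\Lambda\circ\sigma)$, which is the parameter of the contragredient of $J\circ\sigma$.

We turn to (iii). Fix $\lambda\in\Xi$ and let $j_!\tau$, on the orbit $O$, be the localization of $I(\gamma)$. We may assume that $\bH^n(\Sol(j_!\tau))\ne0$. By Lemma \ref{l:orbit}, $\codim O$ is then the codimension of an $H^d$-orbit in $X_\R$, so it is even.

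Let $\cF$ be the solution complex of the localization of $J$. It is the intersection complex extending $\cT[-\codim O]$. If $i$ is the inclusion of $\overline O\setminus O$, there is an exact sequence
$$
\bH^n(\cF)\longrightarrow\bH^n\big(\Sol(j_!\tau)\big)\longrightarrow\bH^{n+1}(i_*i^!\cF).
$$
We show that the last group vanishes. Filter $\overline O\setminus O$ by orbits $j':O'\to Y$. By (\ref{e:thom}) it suffices to show the vanishing of the groups
$$
H^a\big(S\cap O',\ \cH^b(j'^!\cF)\otimes\ori_N\big),\qquad a+b+\dim\varpi(O')=n+1 .
$$
The cosupport condition for intersection complexes gives $\cH^b(j'^!\cF)=0$ for $b\le\codim O'$. Together with (\ref{e:dim}), this leaves only the case where $a=0$, $b=\codim O'+1$, and $O'$ is open in the preimage of an orbit that meets $X_\R$. Then $\codim O'$ is even by hypothesis, so $b$ is odd. However, $\cH^b(j'^!\cF)=0$ unless $b\equiv\codim O$ modulo $2$, by the parity theorem of Lusztig and Vogan \cite[Theorem 1.12]{LV} and Verdier duality. So the group vanishes.

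The first map in the sequence is therefore surjective, and it remains so on $K_H$-invariants. By Proposition \ref{p:formula} we obtain $m(J)\ge m(I(\gamma))$.
\end{proof}

\section{Multiplicity of unitary representations}\label{s:unitary}

Let $V$ be as in Theorem \ref{t:unitary}. Its restriction to the identity component of $G$ is a finite sum of $K$-conjugate irreducible modules, and $V_0$ is the sum of their lowest $K$-types. Once the theorem is known for the identity components of $G$ and $H$, it follows for $G$ and $H$ by taking $K_H$-invariants. We therefore assume that $G$ and $H$ are connected.

By a theorem of Salamanca-Riba \cite{SR}, $V$ is a Vogan--Zuckerman module $A_\fr(\xi)$. Here $\fr$ is a $\theta$-stable parabolic subalgebra with nilradical $\fu$. It is defined by an element $E\in i\fs$, where $\fs$ is a Cartan subalgebra of $\fk$. The weight $\xi\in i\fs^*$ is a character of $\fr$ and is non-negative on the roots in $\fu$. The lowest $K$-type $V_0$ has highest weight
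$$
\mu=\xi+2\rho(\fu\cap\fp_\C).
$$
Among unitarizable irreducible modules with its infinitesimal character, $V$ is the only one that contains $V_0$ \cite[Proposition 6.1]{VZ}.

Let $\Lambda$ be the dominant representative of the infinitesimal character. Let $C$ be the closed $K_\C$-orbit of the opposite parabolic subalgebra $c\fr$, and let $O$ be its preimage in $Y$. Then the localization of $V$ is $j_!\tau$, where $\tau$ is the restriction to $O$ of the line bundle with weight $\Lambda-\rho=\xi$; see \cite{HMSW,Kitchen}. The bundle $F$ comes from $C$, where it has fibre weight $\mu$, and $V_0=H^0(C,F)$. Since $\Lambda$ is the only dominant regular representative, Lemma \ref{l:dominant} shows that $\Xi$ has at most one element.

We call $(\fr,\xi)$ \emph{split} if $\fr$ is stable under $\sigma c$ and $\xi$ vanishes on $\fr\cap\fh_\C$.

\begin{Lemma}\label{l:split}
If $m(V)\ne0$ or $V_0^{K_H}\ne0$, then $(\fr,\xi)$ can be chosen split.
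\end{Lemma}

\begin{proof}
Suppose first that $m(V)\ne0$. Then $\Lambda=\lambda+\rho_0$ with $\lambda\in\Xi$, and $\lambda$ is real. The standard module with quotient $V$ is distinguished, and it is attached to the dense orbit in $O$. By Lemma \ref{l:orbit} that orbit is open in the preimage of an orbit in $X$ with real points. Hence $O$ is a union of fibres of $\varpi$, it meets $S$, and it is stable under $\sigma c$.

Let $\Pi$ be the set of simple roots $\alpha$ such that $\langle\Lambda-\rho,\alpha^\vee\rangle=0$ and $O$ is a union of projective lines of type $\alpha$. It contains the simple roots that belong to $\fr$ and those that belong to $X$. It is stable under the diagram automorphisms defined by $\theta$ and by $\sigma c$, because $O$ and $\Lambda-\rho$ are. The image of $C$ in the partial flag variety of type $\Pi$ is therefore a closed orbit of $\theta$-stable parabolic subalgebras, and its preimage in $Y$ is still $O$. So we may replace $\fr$ by a parabolic subalgebra of this larger type without changing $V$.

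Now $C$ contains the image of a point $x\in X_\R$. After conjugating by $K$ we may assume that this image is $c\fr$. Then $c\fr$ and $\fr$ are stable under $\sigma c$. The character $\xi=\lambda+\rho_0-\rho$ of $c\fr$ vanishes on $x\cap\fk^d$. Hence it vanishes on $c\fr\cap\fk^d$, whose complexification is $\fr\cap\fh_\C$.

Suppose next that $V_0^{K_H}\ne0$. Choose $\fs$ to be $\sigma$-stable, with $\fs\cap\fq$ maximal abelian in $\fk\cap\fq$, and choose a positive system for $\fk$ that is compatible with one for $\fs\cap\fq$. We may assume that $E$ is dominant. The Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{Helgason} then gives $\sigma\mu=-\mu$. Put $E'=-\sigma E$ and $\xi'=-\sigma\xi$, and let $\fu'$ be defined by $E'$. Then
$$
\xi+2\rho(\fu\cap\fp_\C)=\xi'+2\rho(\fu'\cap\fp_\C).
$$
Among all $\fs$-stable subspaces of $\fp_\C$, the space $\fu\cap\fp_\C$ maximizes the inner product of the sum of the weights with $\xi$. Hence $\langle\xi'-\xi,\xi\rangle\ge0$. By symmetry $\langle\xi-\xi',\xi'\rangle\ge0$. Adding these inequalities we get $\xi=\xi'$.

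So the two sums of weights are equal. Evaluating them at $E$ shows that $\fu'\cap\fp_\C$ contains every weight space on which $E$ is positive. As the dimensions agree, $\fu'\cap\fp_\C=\fu\cap\fp_\C$.

Let $\fr''$ be defined by $E+E'\in i(\fs\cap\fq)$. Its nilradical has the same intersection with $\fp_\C$ as $\fu$. A root that is positive on $\xi$ is positive on $E$ and on $E'$, hence on $E+E'$. So $A_{\fr''}(\xi)$ is defined. It has the same infinitesimal character and lowest $K$-type as $V$, and hence is equivalent to $V$. Since $E+E'\in\fp^d$ and $\sigma\xi=-\xi$, the pair $(\fr'',\xi)$ is split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unitary}]
By Lemma \ref{l:split} we may assume that $(\fr,\xi)$ is split, since otherwise both spaces are zero. Then $c\fr$ contains a point of $X_\R$, and $\Lambda=\lambda+\rho_0$ with $\lambda$ real. Thus $\Xi=\{\lambda\}$. Moreover $O=\varpi^{-1}(Q)$, where $Q$ is the preimage of $C$ in $X$. This is the second case considered in Section \ref{s:formula}.

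The set $C_\R$ of real points of $C$ is a real flag manifold of $H^d$. It is Zariski dense in $C$, and it is a single orbit of $K_H$. Let $K_1$ be the stabilizer of $c\fr$ in $K_H$. The map $S\cap O\to C_\R$ is a fibre bundle with connected fibres. The bundles $\tau$, $\cL$ and $N_\R$ are pulled back from $C_\R$, and so is $\cK$. By Proposition \ref{p:formula} and Lemma \ref{l:orbit} we have $m(V)=1$ if $K_1$ acts trivially on the fibre $F_{c\fr}$, and $m(V)=0$ otherwise.

If $K_1$ acts trivially on $F_{c\fr}$, then $V_0^{K_H}\ne0$ by the Cartan--Helgason theorem. Conversely, let $0\ne v_0\in V_0^{K_H}$. As a section of $F$, $v_0$ cannot vanish identically on the Zariski dense orbit $C_\R$, so it vanishes nowhere on $C_\R$. Hence $K_1$ acts trivially on $F_{c\fr}$, and $v_0$ is determined by its value at $c\fr$. We conclude that
$$
m(V)=\dim V_0^{K_H}\le1 .
$$

It remains to show that a non-zero $\eta\in\Hom_H(V^\infty,\C)$ does not vanish at $v_0$. Let $f\in\cB(X_\R,\cL_\lambda)$ be the image of $v_0$ under the homomorphism that corresponds to $\eta$. By the remark after Lemma \ref{l:orbit}, $f$ is a delta function along $Q_\R$. Its coefficient is the pull-back of a nowhere vanishing $K_H$-invariant section of $\cL_\lambda\otimes|\det N_\R|$ over $C_\R$. Since $\lambda$ is real, this bundle has a $K_H$-invariant positive section, and the coefficient is a non-zero constant multiple of that section. We may take $1_\lambda$ positive as well. By Lemma \ref{l:dual} and (\ref{e:poisson}) we have $\eta(v_0)=\langle f,1_\lambda\rangle$. This is a non-zero multiple of the integral of a positive density over $Q_\R$, so $\eta(v_0)\ne0$.
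\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ban87} E.~P. van den Ban, Invariant differential operators on a semisimple symmetric space and finite multiplicities in a Plancherel formula, \emph{Ark. Mat.} 25 (1987).
\bibitem{Ban88} E.~P. van den Ban, The principal series for a reductive symmetric space I. $H$-fixed distribution vectors, \emph{Ann. Sci. \'Ecole Norm. Sup.} 21 (1988).
\bibitem{BD} E.~P. van den Ban and P. Delorme, Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs, \emph{J. Funct. Anal.} 80 (1988).
\bibitem{BKS} E.~P. van den Ban, J.~J. Kuit and H. Schlichtkrull, $K$-invariant cusp forms for reductive symmetric spaces of split rank one, arXiv:1806.08248.
\bibitem{BB} A. Beilinson and J. Bernstein, Localisation de $\fg$-modules, \emph{C. R. Acad. Sci. Paris} 292 (1981).
\bibitem{Bien} F. Bien, \emph{$\cD$-modules and spherical representations}, Princeton University Press, 1990.
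\bibitem{CD} J. Carmona and P. Delorme, Base m\'eromorphe de vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs, \emph{J. Funct. Anal.} 122 (1994).
\bibitem{FLO} B. Feigon, E. Lapid and O. Offen, On representations distinguished by unitary groups, with an appendix by A. Aizenbud and E. Lapid, \emph{Publ. Math. IH\'ES} 115 (2012).
\bibitem{FJ} M. Flensted-Jensen, Discrete series for semisimple symmetric spaces, \emph{Ann. of Math.} 111 (1980).
\bibitem{HMSW} H. Hecht, D. Mili\v ci\'c, W. Schmid and J.~A. Wolf, Localization and standard modules for real semisimple Lie groups I, \emph{Invent. Math.} 90 (1987).
\bibitem{Helgason} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.
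\bibitem{KKMOOT} M. Kashiwara, A. Kowata, K. Minemura, K. Okamoto, T. Oshima and M. Tanaka, Eigenfunctions of invariant differential operators on a symmetric space, \emph{Ann. of Math.} 107 (1978).
\bibitem{KaS} M. Kashiwara and W. Schmid, Quasi-equivariant $\cD$-modules, equivariant derived category, and representations of reductive Lie groups, in \emph{Lie theory and geometry}, Birkh\"auser, 1994.
\bibitem{Kitchen} S.~N. Kitchen, Cohomology of standard modules on partial flag varieties, arXiv:1101.3024.
\bibitem{KO} T. Kobayashi and T. Oshima, Finite multiplicity theorems for induction and restriction, \emph{Adv. Math.} 248 (2013).
\bibitem{KKS} B. Kr\"otz, J.~J. Kuit and H. Schlichtkrull, Discrete series representations with non-tempered embedding, arXiv:2103.08296.
\bibitem{LV} G. Lusztig and D.~A. Vogan, Singularities of closures of $K$-orbits on flag manifolds, \emph{Invent. Math.} 71 (1983).
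\bibitem{Matsuki} T. Matsuki, The orbits of affine symmetric spaces under the action of minimal parabolic subgroups, \emph{J. Math. Soc. Japan} 31 (1979).
\bibitem{Milicic} D. Mili\v ci\'c, Intertwining functors and irreducibility of standard Harish-Chandra sheaves, in \emph{Harmonic analysis on reductive groups}, Birkh\"auser, 1991.
\bibitem{OM} T. Oshima and T. Matsuki, A description of discrete series for semisimple symmetric spaces, \emph{Adv. Stud. Pure Math.} 4 (1984).
\bibitem{Prasad} D. Prasad, Generic representations for symmetric spaces, \emph{Adv. Math.} 350 (2019).
\bibitem{SR} S.~A. Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_\fq(\lambda)$ modules: the strongly regular case, \emph{Duke Math. J.} 96 (1999).
\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, Microfunctions and pseudo-differential equations, Lecture Notes in Math. 287, Springer, 1973.
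\bibitem{Sun} B. Sun, Cohomologically induced distinguished representations and cohomological test vectors, \emph{Duke Math. J.} 168 (2019).
\bibitem{ST} M. Suzuki and H. Tamori, Epsilon dichotomy for linear models: the Archimedean case, \emph{Int. Math. Res. Not.} (2023).
\bibitem{Vogan81} D.~A. Vogan, \emph{Representations of real reductive Lie groups}, Birkh\"auser, 1981.
\bibitem{Vogan83} D.~A. Vogan, Irreducible characters of semisimple Lie groups III, \emph{Invent. Math.} 71 (1983).
\bibitem{Vogan88} D.~A. Vogan, Irreducibility of discrete series representations for semisimple symmetric spaces, \emph{Adv. Stud. Pure Math.} 14 (1988).
\bibitem{VZ} D.~A. Vogan and G.~J. Zuckerman, Unitary representations with non-zero cohomology, \emph{Compositio Math.} 53 (1984).
\end{thebibliography}

\end{document}
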